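# Lipschitz maps have big biLipschitz pieces only on uniformly rectifiable sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that an Ahlfors regular subset of $\mathbb R^N$ satisfies Jones's decomposition theorem for Lipschitz maps if and only if it is uniformly rectifiable. It is enough to test maps into $\mathbb R^{N+1}$.

The proof adapts the method of shortcuts, used by Le Donne, Li and Rajala and by Joseph and Rajala, to sets that need not have invisible pieces. We also construct an Ahlfors $1$-regular planar set on which every Lipschitz function has an image of measure zero.

**Contents**

1. Introduction
2. Preliminaries
3. Blow-up
4. Construction of the shortcuts
5. The map $f$ is regular
6. The map $f$ has no big biLipschitz piece
7. A regular set that cannot be mapped onto an interval

## 1. Introduction

Uniform rectifiability was introduced by David and Semmes [5, 6] as a scale-invariant form of rectifiability. One of its basic tools is a theorem of Jones [8], which followed work of David [4]. It says that a Lipschitz map from a cube to a Euclidean space is biLipschitz on each of boundedly many sets, and that the rest of the cube has an image of small Hausdorff content. Schul [17] extended this to metric space targets, after a qualitative version due to Kirchheim [12]. On which other domains does the theorem hold? Questions of this kind are studied in [7].

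Le Donne, Li and Rajala [13] proved that it fails on the Heisenberg group and on snowflaked regular spaces. They add shortcuts at all locations and scales, which destroys the biLipschitz pieces and preserves Ahlfors regularity. Joseph and Rajala [9] combined shortcuts with a blow-up argument to treat products of snowflaked lines.

Li and Schul [14] then obtained a qualitative converse. A metric space of positive lower density is rectifiable if and only if every Lipschitz map from a subset to a metric space, with image of positive measure, has a biLipschitz piece of positive measure. This says nothing about sets that are rectifiable but not uniformly so, and it uses abstract targets. To our knowledge, the converse of the quantitative theorem has remained open. We prove it for subsets of Euclidean spaces (see Section 2 for the definitions).

**Theorem 1.1.** *Let $E\subset\mathbb R^N$ be Ahlfors $\alpha$-regular. Below, $B=E\cap B(x,r)$ with $x\in E$ and $0<r\le\operatorname{diam}E$. The following are equivalent.*

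1. *$\alpha$ is an integer and $E$ is uniformly rectifiable.*
2. *For every $\varepsilon>0$ there is $M$ with the following property. For every $B$ and every $1$-Lipschitz map $f$ from $B$ to a metric space, there are sets $F_1,\dots,F_M\subset B$ such that $f$ is $M$-biLipschitz on each $F_j$ and $\mathcal H^\alpha_\infty\big(f(B\setminus\bigcup F_j)\big)\le\varepsilon r^\alpha$.*
3. *For every $\varepsilon>0$ there is $M$ with the following property. For every $B$, every $1$-Lipschitz map $f:B\to\mathbb R^{N+1}$ with $\mathcal H^\alpha_\infty(f(B))\ge\varepsilon r^\alpha$ is $M$-biLipschitz on a set of $\mathcal H^\alpha$-measure at least $r^\alpha/M$.*

The implications $(1)\Rightarrow(2)\Rightarrow(3)$ follow from known results. For the remaining one, it is sufficient to prove the next statement.

**Theorem 1.2.** *There is an absolute constant $L$ with the following property. Let $E\subset\mathbb R^N$ be Ahlfors $\alpha$-regular and not uniformly rectifiable, and let $M\ge1$. Then there are $x\in E$, $0<r\le\operatorname{diam}E$ and an $L$-regular map $f:\mathbb R^N\to\mathbb R^{N+1}$ such that $\mathcal H^\alpha(F)<r^\alpha/M$ for every $F\subset E\cap B(x,r)$ satisfying*
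$$|f(y)-f(y')|\ge |y-y'|/M\qquad\text{for all }y,y'\in F. \tag{1.1}$$

One might hope to use $\mathbb R^\alpha$ as the target in (3). This is impossible already for $\alpha=1$, because the condition can then be vacuous.

**Theorem 1.3.** *There is a compact Ahlfors $1$-regular set $X\subset\mathbb R^2$ such that $f(X)$ has Lebesgue measure zero for every Lipschitz function $f:X\to\mathbb R$.*

Without regularity, such a set of positive length goes back to Vitushkin, Ivanov and Melnikov [18], see also [10]. In contrast, every compact metric space of Hausdorff dimension larger than $1$ has a Lipschitz map onto an interval [11].

The proof of Theorem 1.2 goes as follows. We first find a single non-flat measure $\nu$ that appears as an approximate blow-up of $E$ at arbitrarily many nested scales. Let $W$ be the space of directions in which $\nu$ is translation invariant. The support of $\nu$ contains two points whose difference is orthogonal to $W$, and we join them by a shortcut. This changes the derivative of our map, essentially only in directions orthogonal to $W$. Since $\nu$ is not invariant in those directions, small perturbations at later scales restore the derivative on most of $E$. We can then add the next shortcut without increasing the Lipschitz constant.

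The idea of changing derivatives on a set in directions that its measure does not see is familiar from the work of Alberti [1], Alberti and Marchese [2], and Marchese and Schioppa [15]. A related converse problem, on affine approximation of Lipschitz functions, is the subject of Merlo's recent paper [16]. We use no results from these works. Our argument needs the ambient Euclidean space, and it does not decide the analogue of Theorem 1.1 for the uniformly rectifiable metric spaces of [3].

Section 2 contains the definitions and the known implications. In Section 3 we find $\nu$, and in Section 4 we construct the map. Sections 5 and 6 prove Theorems 1.2 and 1.1. Section 7, which is independent of the others, proves Theorem 1.3.

## 2. Preliminaries

Balls are closed unless stated otherwise, and matrices carry the Hilbert–Schmidt norm. The Hausdorff measure $\mathcal H^\alpha$ and the content $\mathcal H^\alpha_\infty$ are defined with the gauge $\operatorname{diam}^\alpha$.

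**Definition 2.1 (Ahlfors regularity).** Let $E\subset\mathbb R^N$ be closed with more than one point, let $\alpha>0$, and put $\mu=\mathcal H^\alpha|_E$. Let $\mathcal B$ be the set of pairs $(x,r)\in E\times(0,\infty)$ with $r\le\operatorname{diam}E$. The set $E$ is *Ahlfors $\alpha$-regular* if, for some $K$,
$$K^{-1}r^\alpha\le\mu(B(x,r))\le Kr^\alpha\qquad\text{for all }(x,r)\in\mathcal B .$$

The upper bound then holds for all balls of $\mathbb R^N$, with the constant $2^\alpha K$.

**Definition 2.2 (Uniform rectifiability).** Such a set is *uniformly rectifiable* if $\alpha=n$ is an integer and there is $C$ with the following property. For each $(x,r)\in\mathcal B$, some $C$-Lipschitz image of a ball of radius $r$ in $\mathbb R^n$ meets $B(x,r)$ in $\mu$-measure at least $r^n/C$.

In particular, every $N$-regular subset of $\mathbb R^N$ is uniformly rectifiable.

**Definition 2.3 (Carleson set).** A Borel set $\mathcal A\subset\mathcal B$ is a *Carleson set* if there is $C$ such that, for all $(x_0,r_0)\in\mathcal B$,
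$$\int_0^{r_0}\mu\big(\{x\in B(x_0,r_0):(x,r)\in\mathcal A\}\big)\frac{dr}r\le Cr_0^\alpha .$$

Finite unions of Carleson sets are Carleson sets, and $\mathcal B$ is not one. When $\alpha=n$ is an integer, put
$$b\beta(x,r)=\inf_V\frac1r\Big(\sup_{y\in E\cap B(x,r)}\operatorname{dist}(y,V)+\sup_{y\in V\cap B(x,r)}\operatorname{dist}(y,E)\Big),$$
where $V$ ranges over the affine $n$-planes.

**Theorem 2.4 (David and Semmes [5], [6, Theorems I.1.57 and I.2.4]).** *Let $E\subset \mathbb R^N$ be Ahlfors $n$-regular, with $0<n<N$ an integer.*

(a) *If $\{b\beta>\varepsilon\}$ is a Carleson set for every $\varepsilon>0$, then $E$ is uniformly rectifiable.*

(b) *If $E$ is uniformly rectifiable, then for every $\varepsilon>0$ there is $C$ with the following property. For each $(x,r)\in\mathcal B$ there is a $C$-biLipschitz map $h:\mathbb R^n\to\mathbb R^{\max\{N,2n+1\}}$ such that $\mu(B(x,r)\setminus h(\mathbb R^n))\le\varepsilon r^n$.*

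The case of a bounded set follows from the unbounded case by adding an $n$-plane at distance $2\operatorname{diam}E$ from $E$. Part (b) is trivial for $n=N$.

**Theorem 2.5 (Schul [17]).** *Condition (2) of Theorem 1.1 holds for the cube $[0,1]^n$. That is, for every $\varepsilon>0$ there is $M=M(\varepsilon,n)$ such that every $1$-Lipschitz map from $[0,1]^n$ to a metric space is $M$-biLipschitz on each of $M$ sets, the complement of whose union has an image of content $\mathcal H^n_\infty$ at most $\varepsilon$.*

*Proof of $(1)\Rightarrow(2)\Rightarrow(3)$ in Theorem 1.1.* Assume (1), and take $h$ from Theorem 2.4(b) with $\varepsilon/2$ in place of $\varepsilon$. The image of $B\setminus h(\mathbb R^n)$ has content at most $\varepsilon r^n/2$. The set $h^{-1}(B)$ lies in a cube of side $2Cr$. Embed the target isometrically in a space $\ell^\infty(Y)$, and extend $f\circ h$ to a $C$-Lipschitz map on that cube. After rescaling, Theorem 2.5 with a parameter small in terms of $\varepsilon$ and $C$ gives (2).

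Assume (2), and apply it with $\varepsilon/2$ to a map as in (3). Some $F_j$ satisfies $\mu(F_j)\ge\mathcal H^\alpha_\infty(f(F_j))\ge\varepsilon r^\alpha/(2M)$. This gives (3). $\square$

We use the following special case of the regular maps of David and Semmes.

**Definition 2.6 (Regular map).** A map $f:\mathbb R^N\to\mathbb R^{N+1}$ is *$L$-regular* if it is $L$-Lipschitz and the preimage of every ball of radius $\sigma$ is covered by two balls of radius $L\sigma$.

For such a map, $\mu(f^{-1}(S))\le 2K(2L\operatorname{diam}S)^\alpha$ for every set $S$. Summing over a cover of $f(F)$ gives
$$\mathcal H^\alpha_\infty(f(F))\ge\frac{\mu(F)}{2K(2L)^\alpha}\qquad\text{for all }F\subset E. \tag{2.1}$$

## 3. Blow-up

From here to the end of Section 6, $E$ is Ahlfors $\alpha$-regular and not uniformly rectifiable. For a Radon measure $\sigma$, a point $z\in\mathbb R^N$ and $s>0$, put
$$\sigma_{z,s}(A)=s^{-\alpha}\sigma(z+sA).$$
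Measures carry the topology of convergence against compactly supported continuous functions.

Let $\mathcal M$ be the closure of $\{\mu_{x,r}:(x,r)\in\mathcal B\}$. We recall three standard consequences of Ahlfors regularity.

- The set $\mathcal M$ is compact.
- Each $\sigma\in\mathcal M$ is nonzero, and $\sigma(B(y,t))$ is comparable to $t^\alpha$ for $y\in\operatorname{spt}\sigma$ and $t\le1$.
- Along a convergent sequence in $\mathcal M$, the supports converge locally in the Hausdorff distance.

A measure is *flat* if it is a multiple of Lebesgue measure on an affine subspace. For a flat measure in $\mathcal M$, this subspace has dimension $\alpha$.

**Proposition 3.1.** *There is a non-flat $\nu_0\in\mathcal M$ such that, for every open neighborhood $U$ of $\nu_0$, the set $\{(x,r)\in\mathcal B:\mu_{x,r}\in U\}$ is not a Carleson set.*

*Proof.* Suppose not. Let $\mathcal A\subset\mathcal B$ be a Borel set such that the closure of $\{\mu_{x,r}:(x,r)\in\mathcal A\}$ contains no flat measure. This closure is compact, so it is covered by finitely many open sets, each of which corresponds to a Carleson set. Hence $\mathcal A$ is a Carleson set.

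If $\alpha$ is not an integer, we may take $\mathcal A=\mathcal B$, which is absurd. Otherwise $\alpha<N$, and the convergence of supports allows us to take $\mathcal A=\{b\beta>\varepsilon\}$ for every $\varepsilon>0$. Then $E$ is uniformly rectifiable by Theorem 2.4(a), a contradiction. $\square$

Let $W$ be the linear space of vectors $w$ such that $\nu_0$ is invariant under translation by $tw$ for all $t\in\mathbb R$. Let $k=\dim W$. We write $P_W$ and $P$ for the orthogonal projections onto $W$ and $W^\perp$.

The support of $\nu_0$ is a union of cosets of $W$. It is not a single coset, since $\nu_0$ would then be flat. So it contains two points $a\pm\lambda e$, where $\lambda>0$ and $e\in W^\perp$ is a unit vector. We set $\nu=(\nu_0)_{a,\lambda}$. This measure has the same space $W$, and
$$w\pm e\in\operatorname{spt}\nu\qquad\text{for all }w\in W. \tag{3.1}$$

**Lemma 3.2.** *We have $\int D\psi\,P_W\,d\nu=0$ for every smooth compactly supported map $\psi$. Moreover, there is $\Psi\in C_c^\infty(\mathbb R^N;\mathbb R^N)$ with $\int D\Psi\,d\nu=P$.*

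*Proof.* The vectors $\int\nabla\psi\,d\nu$, for $\psi\in C_c^\infty(\mathbb R^N)$, form a linear subspace. A vector $w$ is orthogonal to it if and only if the distribution $\partial_w\nu$ vanishes, that is, $w\in W$. The subspace is therefore $W^\perp$. Both claims follow, one coordinate at a time. $\square$

We fix $\Psi$. The letters $c,C$ now denote positive constants that depend only on $E$, $\nu_0$, $a$, $\lambda$, $e$ and $\Psi$. Dyadic cubes are half-open, and $\ell(Q)$ is the side length of $Q$.

**Lemma 3.3.** *There is $\rho_0\in(0,1)$ with the following property. Let $0<\rho\le\rho_0$, let $\kappa=2^{-q}$ with $q\ge1$ an integer, let $G\ge2$ be an integer and $0<\eta<1$, and let $U$ be a neighborhood of $\nu$. Then there are finite families $\mathcal T_0=\{Q_0\},\mathcal T_1,\dots,\mathcal T_{G-1}$, each consisting of disjoint cubes from one common dyadic grid, such that:*

(a) *each cube of $\mathcal T_{j+1}$ lies in a cube $Q\in\mathcal T_j$ and has side at most $\kappa\ell(Q)$;*

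(b) *for each cube $Q$ there are $z_Q$ and $s_Q$ with*
$$\mu_{z_Q,s_Q}\in U,\qquad B(z_Q,s_Q/\rho)\subset Q,\qquad \ell(Q)\le Cs_Q/\rho,$$
*and $Q$ contains a ball $B(x,s_Q/2\rho)$ with $(x,s_Q/2\rho)\in\mathcal B$;*

(c) *$\mu\big(\bigcup\mathcal T_{G-1}\big)\ge(1-\eta)\mu(Q_0)$.*

*Proof.* We may assume that $U$ is open. For $(x,r)\in\mathcal B$ put $z=x+ra$ and $s=\lambda r$, so that $\mu_{z,s}=(\mu_{x,r})_{a,\lambda}$. By Proposition 3.1, the set $\mathcal A$ of pairs with $\mu_{z,s}\in U$ is not a Carleson set. This remains true after discarding the pairs with $s/\rho>\operatorname{diam}E$. For $\rho_0$ small we have $|z-x|\le s/2\rho$.

By the one-third trick, there are $3^N$ dyadic grids such that every ball lies in a cube of comparable size from one of them. Assign in this way a cube containing $B(z,s/\rho)$ to each pair in $\mathcal A$. These cubes satisfy (b). Sort them into finitely many families according to the grid and to $\log_2\ell(Q)$ modulo $q$. Within a family, the *children* of $Q$ are the maximal cubes strictly contained in $Q$.

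Suppose that, in every family, the descendants of order $G-1$ of every cube $Q$ have total measure at most $(1-\eta)\mu(Q)$. By iteration,
$$\sum_{Q'\subset Q}\mu(Q')\le\frac G\eta\,\mu(Q)$$
within each family. The pairs assigned to a cube $Q$ have $x\in Q$ and $r$ comparable to $\rho\ell(Q)$. So they contribute at most $C\mu(Q)$ to the integral in Definition 2.3. The cubes that contribute for $(x_0,r_0)$ lie in $B(x_0,Cr_0/\rho)$. Summing over the maximal ones shows that $\mathcal A$ is a Carleson set, a contradiction.

Hence, for some $Q_0$, the descendants of order $G-1$ have measure larger than $(1-\eta)\mu(Q_0)$. We keep finitely many of them for which (c) holds, together with their ancestors up to $Q_0$. $\square$

By (b), the numbers $m_Q=\mu(Q)/s_Q^\alpha$ satisfy
$$c\rho^{-\alpha}\le m_Q\le C\rho^{-\alpha}. \tag{3.2}$$
A *cell* of $Q$ is a dyadic subcube of side $\kappa\ell(Q)$. By (a), each child of $Q$ lies in a cell of $Q$.

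## 4. Construction of the shortcuts

### 4.1. Motivation: paying for a shortcut

In [13, 9], the strict triangle inequality of a snowflake makes a shortcut invisible from far away. Shortcuts can then be accumulated over all scales at no cost. We have no such inequality, since $E$ may look like a plane over long ranges of scales.

Our new distance will be $|f(x)-f(y)|$. The map $f$ creates a shortcut by bending lines parallel to $e$ into the shape of an $\Omega$ with a narrow neck. This multiplies the derivative by a bounded factor, which we cannot afford at every step. Between two shortcuts we therefore use Lemma 3.2 to bring the derivative back to its original value. We do so in many small steps, so that the fluctuations form a martingale of small variance.

### 4.2. A single shortcut

Write $y\in\mathbb R^N$ as $y=te+y'+w$, with $w\in W$ and $y'\perp(\mathbb Re\oplus W)$. Let $A_0:\mathbb R^N\to\mathbb R^2$ be the linear map $A_0y=(t,0)$. Fix three smooth even functions on $\mathbb R$:

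- $b$, with values in $[0,1]$, supported in $\{1/2\le|t|\le3/2\}$, with $b(1)=1$;
- $H$, supported in $[-3,3]$, with $H'\le0$ on $[0,\infty)$ and $H'=-1$ on $[1/2,3/2]$;
- $\chi$, with values in $[0,1]$, supported in $[-2,2]$, and equal to $1$ on $[-1,1]$.

Put $C_b=\sup|(tb(t))'|$ and $c_0=1/(1+C_b)$. For $\Lambda\ge1/c_0$ and $R\ge1$, define
$$v(y)=\chi(|y'|)\,\chi(|w|/R)\,\Big(-(1-\Lambda^{-1})\,t\,b(t),\ H(t)\Big),\qquad g=A_0+v .$$
The map $v$ is supported in $T=\{|t|\le3,\ |y'|\le2,\ |w|\le2R\}$. For an absolute constant $C_0\ge1$,
$$|v|\le C_0,\qquad|Dv|\le C_0,\qquad|Dv\,P_W|\le C_0/R. \tag{4.1}$$

**Lemma 4.1.** *Let $y,\tilde y$ lie on a line parallel to $e$, with coordinates $t,\tilde t$.*

(a) *If $t\tilde t\ge0$ or $|t-\tilde t|\le1/2$, then $|g(y)-g(\tilde y)|\ge c_0|t-\tilde t|$.*

(b) *In all cases, $|g(y)-g(\tilde y)|\ge|t-\tilde t|/\Lambda$.*

(c) *If $w\in W$ and $|w|\le R$, then $|g(w+e)-g(w-e)|=2/\Lambda$.*

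*Proof.* On the line we have $g=(g_1,g_2)$, where
$$g_1(t)=t-\theta(1-\Lambda^{-1})\,t\,b(t),\qquad g_2(t)=\theta H(t),$$
for a constant $\theta\in[0,1]$. On $[0,\infty)$ we have $g_1'-C_bg_2'\ge1$, and on $(-\infty,0]$ we have $g_1'+C_bg_2'\ge1$. This gives (a) and (b) when $t\tilde t\ge0$.

If $\tilde t<0<t$, then $g_1(t)\ge t/\Lambda$ and $g_1(\tilde t)\le\tilde t/\Lambda$, which gives (b). If also $t-\tilde t\le1/2$, then $g_1(t)-g_1(\tilde t)=t-\tilde t$, which gives (a). In (c) we have $\theta=1$, $g_1(\pm1)=\pm1/\Lambda$ and $g_2(1)=g_2(-1)$. $\square$

Let $C_1=6(1+C_0)$. We call a linear map $A:\mathbb R^N\to\mathbb R^2$ *admissible* if
$$AP=A,\qquad|A|\le C_1,\qquad|Ae|\ge c_0/2.$$

**Lemma 4.2.** *For every $y$, the map $Dg(y)P$ is joined to $A_0$ by a path of admissible maps of length at most $C_1$.*

*Proof.* The rows $a_1,a_2$ of $Dg(y)P$ lie in $W^\perp$ and have norm at most $1+C_0$. By Lemma 4.1(a), $|Dg(y)e|\ge c_0$, so $|\langle a_i,e\rangle|\ge c_0/2$ for some $i$. If this holds for $i=2$, use the polygonal path
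$$(a_1,a_2)\to(e,a_2)\to(e,0).$$
Otherwise use
$$(a_1,a_2)\to(a_1,e)\to(e,e)\to(e,0).$$
Along each segment one row is fixed, and its $e$-component has absolute value at least $c_0/2$. $\square$

### 4.3. The parameters

Fix $M\ge1$. The constant $L$ of Proposition 5.2 is absolute. The constants $C_2$ in (4.5) and $c_1\le1$ in (6.1) depend on none of the parameters below. We choose these parameters in the following order.

1. Let $\eta\in(0,1/2)$ be a small constant multiple of $1/M$, specified in Section 6. Put
$$\Lambda=\max\{(4+2L)M,\ 1/c_0\},\qquad\varepsilon=\frac{c_0}{16\Lambda},\qquad\Gamma=2+c_1^{-1}\Lambda^\alpha\log(1/\eta).$$
2. Choose $R\ge1$ with $C_2\Gamma R^{-2}\le\eta\varepsilon^2/8$. Choose a $1$-separated set $\mathcal W\subset W\cap B(0,R)$ with at least $cR^k$ points.
3. Choose $\rho\le\rho_0$ so small that $p:=R^k\rho^\alpha\le1$, that $T\cup\operatorname{spt}\Psi\subset B(0,1/2\rho)$, and that $C\rho\le\varepsilon$ for the constant $C$ in the proof of Lemma 5.1.
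4. Put $I=1+\lceil\Lambda^\alpha\log(1/\eta)/(c_1p)\rceil$. Then $Ip\le\Gamma$.
5. Choose an integer $J$ so large that $C_2I\rho^{-2\alpha}/J\le\eta\varepsilon^2/8$ and Lemma 4.3(a) holds. Put $G=I(J+1)$ and $\delta=\varepsilon/(6G)$.
6. Choose $\kappa$ and $U$ so small that the rest of Lemma 4.3 holds.

Let $\mathcal T=\bigcup_j\mathcal T_j$ be given by Lemma 3.3. A cube of $\mathcal T_j$ is a *shortcut cube* if $J+1$ divides $j$, and a *correcting cube* otherwise. There are $I$ generations of shortcut cubes.

### 4.4. The perturbations

To each $Q\in\mathcal T$ we attach an admissible map $A_Q$, a perturbation $u_Q:\mathbb R^N\to\mathbb R^2$, and two matrix-valued functions $\Delta_Q$ and $\zeta_Q$ on $Q$.

For a shortcut cube $Q$, put
$$A_Q=A_0,\qquad u_Q(x)=s_Q\,v\Big(\frac{x-z_Q}{s_Q}\Big),\qquad\zeta_Q=Du_Q\,P_W .$$
On a cell $S$ of $Q$ with centre $x_S$, put $\Delta_Q=Du_Q(x_S)P$. By Lemma 4.2, there are admissible maps
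$$A^{(0)}=A_0+Du_Q(x_S)P,\quad A^{(1)},\ \dots,\ A^{(J)}=A_0$$
whose consecutive differences have norm at most $C_1/J$.

For a correcting cube $Q'\subset S$ lying $i$ generations below $Q$, with $1\le i\le J$, put
$$A_{Q'}=A^{(i-1)},\qquad\Delta_{Q'}=A^{(i)}-A^{(i-1)},$$
$$u_{Q'}(x)=s_{Q'}\,m_{Q'}\,\Delta_{Q'}\Psi\Big(\frac{x-z_{Q'}}{s_{Q'}}\Big),\qquad\zeta_{Q'}=Du_{Q'}-\Delta_{Q'} .$$

In all cases, if $Q'$ is a child of $Q$, then $\Delta_Q$ is constant on $Q'$ and
$$A_{Q'}=A_Q+\Delta_Q|_{Q'}. \tag{4.2}$$

**Lemma 4.3.** *If $J$ is large, and then $\kappa$ and $U$ are small, the following hold for every $Q\in\mathcal T$.*

(a) *$u_Q$ is supported in $B(z_Q,s_Q/2\rho)$ and $|u_Q|\le C_0s_Q$. If $Q$ is a correcting cube, then $|Du_Q|\le\varepsilon$.*

(b) *Each cell of $Q$ has diameter at most $s_Q/4\Lambda$, and $Du_Q$ oscillates by at most $\delta$ on it.*

(c) *The $\mu$-average of $\zeta_Q$ over $Q$ has norm at most $\delta$.*

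(d) *For each $w\in\mathcal W$, both balls $B(z_Q+s_Q(w\pm e),s_Q/2\Lambda)$ have $\mu$-measure at least $c\Lambda^{-\alpha}s_Q^\alpha$.*

*Proof.* For a correcting cube, (3.2) gives
$$|u_Q|/s_Q+|Du_Q|+|\Delta_Q|\le C\rho^{-\alpha}/J. \tag{4.3}$$
Together with (4.1) and the choice of $\rho$, this proves (a). The quantities $s_Q|D^2u_Q|$ and $\ell(Q)/s_Q$ are bounded in terms of the parameters preceding $\kappa$, which proves (b).

Write $\sigma=\mu_{z_Q,s_Q}$. For a shortcut cube, the average in (c) is $m_Q^{-1}\int Dv\,P_W\,d\sigma$. For a correcting cube we have $\Delta_QP=\Delta_Q$, so the average is $\Delta_Q\big(\int D\Psi\,d\sigma-P\big)$. By Lemma 3.2, both tend to zero as $\sigma\to\nu$, uniformly in $Q$.

Finally, by (3.1), the open balls of radius $1/2\Lambda$ about $w\pm e$ have $\nu$-measure larger than $c\Lambda^{-\alpha}$. These finitely many strict inequalities persist near $\nu$, which proves (d). $\square$

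### 4.5. The map

We discard the cubes on which the accumulated error is too large. On each cell of $Q$ of positive measure, let $\xi_Q$ be the $\mu$-average of $\zeta_Q$ over the cell minus its average over $Q$. Put $\xi_Q=0$ elsewhere. By Lemma 4.3(b) and (c), on cells of positive measure,
$$|Du_Q-\Delta_Q-\xi_Q|\le3\delta. \tag{4.4}$$

Let $\Xi_j=\sum_{Q\in\mathcal T_j}\xi_Q$. Let $\mathcal G_j$ be the $\sigma$-algebra on $Q_0$ generated by the cubes of generations at most $j$ and by the cells of the cubes of generations less than $j$. The cubes of $\mathcal T_j$ are atoms of $\mathcal G_j$. Thus $\Xi_j$ is $\mathcal G_{j+1}$-measurable and has conditional expectation zero given $\mathcal G_j$.

The set $T$ is covered by $CR^k$ unit balls. For a shortcut cube, (4.1) and (3.2) therefore give
$$\int_Q|\zeta_Q|^2d\mu\le CR^{-2}R^ks_Q^\alpha\le CR^{-2}p\,\mu(Q).$$
For the $IJ$ generations of correcting cubes we use (4.3). Since $\int|\xi_Q|^2d\mu\le\int_Q|\zeta_Q|^2d\mu$, we obtain
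$$\sum_j\int|\Xi_j|^2d\mu\le C_2\Big(\frac{Ip}{R^2}+\frac{I\rho^{-2\alpha}}J\Big)\mu(Q_0)\le\frac{\eta\varepsilon^2}4\mu(Q_0). \tag{4.5}$$

We say that $Q\in\mathcal T_j$ is *retained* if $|\sum_{i<j'}\Xi_i|\le\varepsilon/2$ on $Q$ for all $j'\le j$. These sums are constant on $Q$, and the ancestors of a retained cube are retained. Let $E_0$ be the union of the retained cubes of $\mathcal T_{G-1}$. Doob's inequality, (4.5) and Lemma 3.3(c) give
$$\mu(Q_0\setminus E_0)\le2\eta\,\mu(Q_0). \tag{4.6}$$

For a retained cube $Q$, put $\varphi_Q=A_0+\sum u_{Q'}$, where the sum runs over the strict ancestors $Q'$ of $Q$. By (4.2) and (4.4),
$$|D\varphi_Q-A_Q|\le\varepsilon/2+3G\delta=\varepsilon\qquad\text{on }Q. \tag{4.7}$$

We finally define
$$\varphi=A_0+\sum_{Q\text{ retained}}u_Q,\qquad f(x)=\big(x-\langle x,e\rangle e,\ \varphi(x)\big)\in e^\perp\times\mathbb R^2=\mathbb R^{N+1}.$$

## 5. The map $f$ is regular

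For distinct $x,y\in\mathbb R^N$, let $Q(x,y)$ be the smallest retained cube that contains both, if there is one. The next lemma says that only this cube matters for the pair.

**Lemma 5.1.** *Put $g_{x,y}=A_Q+u_Q$ if $Q=Q(x,y)$ exists, and $g_{x,y}=A_0$ otherwise. Then*
$$\big|\varphi(x)-\varphi(y)-\big(g_{x,y}(x)-g_{x,y}(y)\big)\big|\le3\varepsilon|x-y| .$$

*Proof.* Since $Q$ is convex, (4.7) shows that replacing $\varphi_Q$ by $A_Q$ costs at most $\varepsilon|x-y|$. It remains to estimate the contribution of the retained cubes that contain exactly one of the two points.

Consider those that contain $x$ but not $y$, and let $Q'$ be the largest one with $u_{Q'}(x)\ne0$, if any. Then $x\in B(z_{Q'},s_{Q'}/2\rho)$ and $y\notin B(z_{Q'},s_{Q'}/\rho)$, so $\ell(Q')\le C|x-y|$. The sides of the cubes containing $x$ decrease at least geometrically, and each of these cubes $Q''$ has $s_{Q''}\le\rho\ell(Q'')/2$. By Lemma 4.3(a), their total contribution is at most
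$$C_0\rho\,\ell(Q')\le C\rho|x-y|\le\varepsilon|x-y|.$$
The same estimate holds with $x$ and $y$ exchanged. $\square$

In particular, $\varphi$ is $L_1$-Lipschitz with the absolute constant $L_1=C_1+C_0+2$.

**Proposition 5.2.** *The map $f$ is $L$-regular, with $L=4+(8+16L_1)/c_0$.*

*Proof.* The Lipschitz bound is clear. We first study a line parallel to $e$. Call a pair $x,y$ of distinct points on it *good* if
$$|\varphi(x)-\varphi(y)|\ge\tfrac14c_0|x-y|.$$
We apply Lemma 5.1 and recall that $4\varepsilon\le c_0/4$.

- If $Q(x,y)$ does not exist or is a correcting cube, the pair is good. This follows from admissibility and Lemma 4.3(a).
- If $Q=Q(x,y)$ is a shortcut cube, Lemma 4.1(a) shows that the pair is good in two cases: when $|x-y|\le s_Q/2$, and when both points lie in the same closed half-space bounded by $z_Q+e^\perp$.
- If $Q(x,y)$ is a shortcut cube, Lemma 4.1(b) always gives $|\varphi(x)-\varphi(y)|\ge|x-y|/2\Lambda$.

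We claim that if three points of the line have $\varphi$-images at mutual distances at most $\sigma$, then two of the points are at distance at most $4\sigma/c_0$.

Suppose not. Then none of the three pairs is good. Let $x,y$ be the two extreme points. The cube $Q=Q(x,y)$ is a shortcut cube, it contains all three points, and $|x-y|>s_Q/2$. The third observation gives $\sigma\ge s_Q/4\Lambda$.

Two of the three points lie in the same closed half-space bounded by $z_Q+e^\perp$. As they do not form a good pair, $Q$ is not the smallest retained cube containing them. They therefore lie in one cell of $Q$. By Lemma 4.3(b), their distance is at most $s_Q/4\Lambda\le\sigma$. This contradiction proves the claim.

Now take three points of $\mathbb R^N$ whose images under $f$ lie in a ball of radius $\sigma$. Project them orthogonally onto the line parallel to $e$ through the first one. Each point moves by at most $2\sigma$, so the projections have $\varphi$-images at mutual distances at most $(2+4L_1)\sigma$. By the claim, two of the original points are at distance at most $L\sigma$.

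Thus the preimage of the ball does not contain three points at mutual distances larger than $L\sigma$. It is therefore covered by two balls of radius $L\sigma$. $\square$

## 6. The map $f$ has no big biLipschitz piece

**Proposition 6.1.** *If $F\subset E\cap Q_0$ satisfies (1.1), then $\mu(F)\le3\eta\,\mu(Q_0)$.*

*Proof.* Let $Q$ be a retained shortcut cube, write $s=s_Q$, and let $w\in\mathcal W$. The points $x^\pm=z_Q+s(w\pm e)$ lie in different cells of $Q$, so $Q(x^+,x^-)=Q$. They have the same projection onto $e^\perp$. By Lemmas 4.1(c) and 5.1,
$$|f(x^+)-f(x^-)|\le 2s/\Lambda+6\varepsilon s\le3s/\Lambda .$$
If $y^\pm\in B(x^\pm,s/\Lambda)$, it follows that
$$|f(y^+)-f(y^-)|\le(3+2L)s/\Lambda<s/M\le|y^+-y^-|/M .$$
Hence $F$ misses at least one of the two balls $B(x^\pm,s/\Lambda)$.

Choose such a ball for each $w\in\mathcal W$. The chosen balls are disjoint and lie in $Q$. By Lemma 4.3(b), each contains every cell that meets the concentric ball of half the radius. By Lemma 4.3(d) and (3.2), the union $H_Q$ of the cells of $Q$ that miss $F$ satisfies
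$$\mu(H_Q)\ge c\Lambda^{-\alpha}R^ks^\alpha\ge c_1\Lambda^{-\alpha}p\,\mu(Q). \tag{6.1}$$

For $0\le i<I$, let $Y_i$ be the union of the retained cubes of $\mathcal T_{i(J+1)}$ that meet $F$. Each cube of $Y_{i+1}$ lies in $Q\setminus H_Q$ for some cube $Q$ of $Y_i$. Therefore
$$\mu(Y_{I-1})\le(1-c_1\Lambda^{-\alpha}p)^{I-1}\mu(Q_0)\le\eta\,\mu(Q_0).$$
Since $F\cap E_0\subset Y_{I-1}$, the proposition follows from (4.6). $\square$

*Proof of Theorem 1.2.* By Lemma 3.3(b), $Q_0$ contains a ball $B(x,r)$ with $(x,r)\in\mathcal B$ and $\mu(Q_0)\le Cr^\alpha$. With this constant $C$, choose $\eta<1/(3CM)$ in Section 4.3. Propositions 5.2 and 6.1 give the result. $\square$

*Proof of $(3)\Rightarrow(1)$ in Theorem 1.1.* Suppose that (3) holds and (1) fails. Let $M$ be given by (3) for $\varepsilon=(2K^2)^{-1}(2L^2)^{-\alpha}$. Apply Theorem 1.2 with this $M$. By (2.1), the $1$-Lipschitz map $f/L$ sends $E\cap B(x,r)$ to a set of content at least $\varepsilon r^\alpha$. So it is $M$-biLipschitz on a subset of measure at least $r^\alpha/M$. This subset satisfies (1.1), which is a contradiction. $\square$

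## 7. A regular set that cannot be mapped onto an interval

We prove Theorem 1.3. We repeatedly double a family of horizontal segments and then remove half of their length. The removal is spread over more and more scales. The notation of this section is independent of the previous ones.

### 7.1. The set

Divide the positive integers into consecutive blocks, the $k$-th of which has $k$ elements. Let $k(j)$ be the number of the block containing $j$, and put $\varepsilon_j=1-2^{-1/k(j)}$. Then $\varepsilon_j\le1/2$, $\varepsilon_j\to0$, and the sum of the $\varepsilon_j$ over a block is less than $1$.

Let $Z_0=[0,1]$ and $\ell_0=\gamma_0=1$. To obtain $Z_j$, replace each interval of $Z_{j-1}$ by $n_j\ge2$ equally spaced closed intervals of length $\ell_j=(1-\varepsilon_j)\ell_{j-1}/n_j$, keeping its two endpoints. The new gaps have length $\gamma_j\le4\varepsilon_j\ell_j$.

Let $t_k=\ell_j$, where $j$ is the first element of block $k$, and put
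$$V_k=\Big\{\sum_{i\le k}\omega_it_i:\omega_i\in\{0,1\}\Big\},\qquad X_j=Z_j\times V_{k(j)},\qquad X_0=Z_0\times\{0\}.$$
Each $X_j$ is a finite union of horizontal segments. Let $N_j$ be the sum of the numbers of their endpoints in $X_0,\dots,X_j$. We choose $n_j$ so large that
$$\ell_j\le\min\Big\{\gamma_{j-1},\ \frac{\ell_{j-1}}{4jN_{j-1}}\Big\}. \tag{7.1}$$

Let $X=\big(\bigcap Z_j\big)\times\overline{\bigcup V_k}$. A segment $S$ of $X_j$, with $k=k(j)$, determines a piece $X_S$. It consists of the points of $X$ that project into the same interval of $Z_j$ and have the same digits $\omega_1,\dots,\omega_k$. This piece lies within $2t_{k+1}$ of $S$, and $\operatorname{diam}(S\cup X_S)\le2\ell_j$.

Let $\mu$ be the probability measure that gives equal mass to all pieces of each stage. Since $2^{-k}\le|Z_j|\le2^{1-k}$,
$$\ell_j/2\le\mu(X_S)\le\ell_j. \tag{7.2}$$

Let $x\in X$ and $\ell_j\le r\le\ell_{j-1}$. The ball $B(x,r)$ meets pieces of stage $j$ at boundedly many heights, because $r\le t_{k(j)-1}$ when $k(j)\ge2$, and $t_{i+1}\le t_i/4$ for all $i$. So it meets at most $Cr/\ell_j$ pieces. Since $\gamma_j\le2\ell_j$, the ball $B(x,3r)$ contains at least $cr/\ell_j$ pieces. By (7.2), $\mu(B(x,r))$ is comparable to $r$ for all $r\le1$. Hence $\mu$ is comparable to $\mathcal H^1|_X$, and $X$ is Ahlfors $1$-regular.

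### 7.2. Lipschitz functions on $X$

*Proof of Theorem 1.3.* After rescaling and extension, we may assume that $f:\mathbb R^2\to\mathbb R$ is $1$-Lipschitz. Suppose that $|f(X)|>0$, and put $\tau=f_*\mu$. By the differentiation theorem for measures, there are a density point $y_0$ of $f(X)$ and a number $h\ge1$ such that
$$\tau(D)\le h|D|+o(r)\quad\text{as }r\to0,\text{ uniformly over Borel sets }D\subset B(y_0,10r). \tag{7.3}$$

Fix $m$ with $2^m>5h$. Let $j_0$ and $j_1$ be the last elements of the blocks $k_0$ and $k_0+m$, and put $r=\ell_{j_0}$. All error terms below refer to $k_0\to\infty$ and are uniform in $j_0<j\le j_1$.

By (7.2) and (7.3), at most $13h$ pieces of stage $j_0$ have an image that meets $B(y_0,r)$. These images cover all but $o(r)$ of that interval. Each lies within $o(r)$ of the corresponding interval $f(S)$. So one of these segments, $S_0$, has $|f(S_0)|\ge r/7h$. Let $D_{j_0}$ be the closed middle third of $f(S_0)$.

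For $j>j_0$, obtain $D_j$ from $D_{j-1}$ by removing the open intervals of radius $2\gamma_j$ about the values of $f$ at the endpoints of the segments of $X_j$. Let $D^+_{j-1}$ be the closed $4\ell_j$-neighborhood of $D_{j-1}$. The set $D_{j-1}$ has at most $N_{j-1}+1$ components, so (7.1) and (7.3) give
$$\tau(D_{j-1}^+)\le h|D_{j-1}|+o(r). \tag{7.4}$$

For large $k_0$ we have $\gamma_j\le\ell_j$. Then a segment $S$ of $X_j$ can remove something from $D_{j-1}$ only if $f(X_S)\subset D^+_{j-1}$. It removes at most $8\gamma_j\le64\varepsilon_j\mu(X_S)$. Hence
$$|D_j|\ge(1-64h\varepsilon_j)|D_{j-1}|-\varepsilon_j\,o(r).$$
For large $k_0$ we also have $64h\varepsilon_j\le1/2$, and the $\varepsilon_j$ with $j_0<j\le j_1$ sum to at most $m$. It follows that
$$|D_{j_1}|\ge\frac{e^{-128hm}}{21h}\,r-o(r),\qquad|D_{j_1-1}|\le2|D_{j_1}|+o(r). \tag{7.5}$$

Say that a segment *crosses* $y$ if the values of $f$ at its endpoints lie strictly on opposite sides of $y$. We claim that, for $j_0<j\le j_1$, each $y\in D_j$ is crossed by segments of $X_j$ at $2^{k(j)-k_0}$ different heights.

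If $y\in D_j$, the two ends of a gap created at stage $j$ have values on the same side of $y$. Consider a horizontal chain of segments of $X_j$ separated by such gaps. If its extreme endpoints have values on opposite sides of $y$, then one of its segments crosses $y$.

For $j=j_0+1$, there is such a chain in each of the two copies of $S_0$. Indeed, $f$ takes values on $S_0$ at distance at least $r/21h$ from $y$ on both sides, while $t_{k_0+1}$, $\ell_j$ and $\gamma_j$ are $o(r)$.

For larger $j$, each segment of $X_{j-1}$ that crosses $y$ gives such a chain. If $j$ starts a new block, so does its vertical translate by $t_{k(j)}$. This is because $t_{k(j)}\le\gamma_{j-1}$, while $y\in D_{j-1}$ is at distance at least $2\gamma_{j-1}$ from the values at the endpoints. The claim follows by induction.

Thus every point of $D_{j_1}$ belongs to $f(S)$ for at least $2^m$ segments $S$ of $X_{j_1}$. Each of these segments has $|f(S)|\le2\mu(X_S)$ and $f(X_S)\subset D^+_{j_1-1}$. By (7.4) and (7.5),
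$$2^m|D_{j_1}|\le2\tau(D^+_{j_1-1})\le4h|D_{j_1}|+o(r).$$
Since $2^m>5h$, this contradicts the first inequality of (7.5) for large $k_0$. $\square$

The set $X$ meets every Lipschitz curve in a set of zero length, since otherwise one of its two coordinate projections would have positive measure. So $X$ is not uniformly rectifiable, although condition (3) of Theorem 1.1 holds for it when the target is replaced by $\mathbb R$.
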